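# Friction and diffusion of a heavy disk in a confined gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A disk of mass $M$ and radius $M^{-\alpha}$ moves in a dispersing billiard table together with $N=M^{1/2+\alpha+\varepsilon}$ point particles of mass one. The system is closed and deterministic, and a typical particle hits the disk a power of $M$ times. Chernov and Dolgopyat conjectured that, as $M\to\infty$, the motion of the disk becomes linear if $\varepsilon<0$, an integrated Ornstein–Uhlenbeck process if $\varepsilon=0$, and a Brownian motion if $\varepsilon>0$. We prove all three statements for $0<\alpha<1/4$ and small $|\varepsilon|$, up to the time when the disk approaches a wall. The gas is not in thermal equilibrium: its speeds have a regular density supported in a compact subinterval of $(0,\infty)$. The proofs combine shadowing, a local limit estimate for the disk, and an entropy inequality that controls the effect of recollisions.

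## 1. Introduction

### 1.1. The model

A hard disk of mass $M\gg1$ and radius $r$ shares a planar container $\mathcal D$ with $N$ point particles of mass one. All bodies move freely between collisions and are reflected elastically by the walls. The particles collide elastically with the disk and do not interact with each other. Only the initial state is random.

Let $Q$ and $V$ be the center and velocity of the disk. A particle has position $q$, velocity $v=s(\cos\theta,\sin\theta)$ and energy $E=s^2/2$. At a collision with the disk put $\mathbf n=(q-Q)/r$. Then
$$
w=\langle V-v,\mathbf n\rangle>0,\qquad p=-\frac{2M}{M+1}\,w\,\mathbf n,\qquad V\mapsto V+\frac pM,\qquad v\mapsto v-p. \tag{1.1}
$$
The flow is defined almost everywhere and preserves the Liouville measure $dQ\,dV\prod_i dq_i\,d\theta_i\,dE_i$.

Chernov and Dolgopyat [CD] treated the case $N=1$. They showed that the velocity of the disk diffuses, on a time scale too short for friction to appear. They conjectured [CD, Conjecture 9.1] that friction, and then diffusion of the position, emerge in the regime
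$$
r=M^{-\alpha},\qquad N=\lfloor M^{1/2+\alpha+\varepsilon}\rfloor, \tag{1.2}
$$
with $\alpha>0$ small. This conjecture is our subject. The rate of collisions with the disk has order $\Lambda=Nr\sim M^{1/2+\varepsilon}$.

### 1.2. The container and the gas

**Assumption A1.** The container is the unit torus minus finitely many disjoint convex scatterers with $C^3$ boundaries of positive curvature. It has finite horizon.

**Assumption A2.** The initial speeds are independent, with density $\rho_0=e^{-W}$ on an interval $(s_-,s_+)$, where $0<s_-<s_+<\infty$. The function $W$ is $C^2$, tends to $+\infty$ at both ends, and satisfies $|W'|+|W''|\le C(1+|W|)^{C_0}$ for some $C,C_0$.

The bump function with $W=\mathrm{const}+[(s-s_-)(s_+-s)]^{-1}$ is an example.

**Assumption A3.** Fix an interior point $Q_0$ of $\mathcal D$ and $\mathbf v_0\in\mathbb R^2$. Independently of the speeds, $(Q(0),V(0))$ is uniform in the ball of radius $1/M$ about $(Q_0,\mathbf v_0/\sqrt M)$. Given these data, the positions and directions of the particles are independent and uniform outside the disk.

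### 1.3. Markov approximation

A particle of speed $s$, uniformly distributed outside the disk, collides with it at the rate
$$
d\lambda=\frac{r\,w_+\,d\mathbf n\,d\theta}{2\pi(|\mathcal D|-\pi r^2)}.
$$
Put $a_j=\int s^j\rho_0(s)\,ds$ and
$$
\nu=\frac{4a_1}{|\mathcal D|},\qquad \sigma^2=\frac{8a_3}{3|\mathcal D|}.
$$
Suppose that $|V|\le r$ and that the empirical averages of $s$ and $s^3$ are within $r$ of $a_1$ and $a_3$. Expanding in $V$ gives
$$
\sum_i\int p\,d\lambda=-\nu\Lambda V+O(r\Lambda|V|),\qquad \sum_i\int p\otimes p\,d\lambda=\sigma^2\Lambda I+O(r\Lambda). \tag{1.3}
$$
If collisions were independent, $MV+\nu\Lambda Q$ would therefore behave like a Brownian motion with variance $\sigma^2\Lambda t$.

The difficulty is the accuracy required. Typically $|V|\sim M^{-1/2}$, so friction is a correction of relative size $M^{-1/2}$ to the pressure of the gas. On the other hand, a fraction of order $r\gg M^{-1/2}$ of the particles that hit the disk come back within a bounded time. These recollisions cannot be discarded. They also affect one another through the disk, and chaos amplifies this influence.

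## 2. Statement of results

We assume A1–A3 and (1.2), with $0<\alpha<1/4$. Lift $Q$ to the plane and set
$$
T_0=M^{1/2+\max(\varepsilon,0)},\qquad \mathcal Q(\tau)=Q(\tau T_0),\qquad \mathcal V(\tau)=\sqrt M\,V(\tau T_0).
$$
As in [CD], we follow the disk until it comes near a wall. Let $\tau_*$ be the first $\tau$ with $\operatorname{dist}(\mathcal Q(\tau),\partial\mathcal D)\le\delta_0$.

We say that a process *converges away from the walls* to a limit if, for all $\delta_0,\tau_0>0$, the two can be coupled so that their uniform distance on $[0,\min(\tau_0,\tau_*)]$ tends to zero in probability. Below, $\mathbf W$ is a standard planar Brownian motion, and $\varepsilon_0>0$ depends only on $\alpha$ and $\rho_0$.

### 2.1. Critical number of particles (friction)

**Theorem 1.** *If $\varepsilon=0$, then $(\mathcal Q,\mathcal V)$ converges away from the walls to the solution of*
$$
d\mathbf Q=\mathbf V\,d\tau,\qquad d\mathbf V=-\nu\mathbf V\,d\tau+\sigma\,d\mathbf W,\qquad (\mathbf Q,\mathbf V)(0)=(Q_0,\mathbf v_0).
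$$

### 2.2. More particles (Brownian motion)

For $\varepsilon>0$ the disk forgets its velocity about $M^{2\varepsilon}$ times while it travels a distance of order one.

**Theorem 2.** *If $0<\varepsilon\le\varepsilon_0$, then $\mathcal Q$ converges away from the walls to*
$$
Q_0+\frac\sigma\nu\,\mathbf W(\tau),\qquad\text{where}\quad \frac{\sigma^2}{\nu^2}=\frac{a_3|\mathcal D|}{6a_1^2}.
$$

### 2.3. Fewer particles (linear motion)

**Theorem 3.** *If $-\varepsilon_0\le\varepsilon<0$, then $(\mathcal Q,\mathcal V)$ converges away from the walls to $(Q_0+\tau\mathbf v_0,\mathbf v_0)$.*

Theorems 1–3 are parts (b), (c) and (a) of the conjecture. It was posed for a smooth speed density with no further condition. Assumption A2 is more restrictive, and in particular it excludes the Maxwellian; see Section 8.

### 2.4. Comparison to previous works

The closest work is [CD]. For one particle of unit speed, our $\sigma^2$ is the constant in its Theorem 3. That paper also treats a disk of fixed radius, which we do not. Its authors proposed to reach many particles by extending their equidistribution estimates for standard pairs to four particles. We take a different route, which needs mixing for only one particle in the empty table.

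For a heavy body in an infinite ideal gas, the Ornstein–Uhlenbeck limit is due to Holley [H] and to Dürr, Goldstein and Lebowitz [DGL]. In those models a typical atom hits the body once and escapes. Szász and Tóth [ST] obtained Wiener limits on longer time scales in one dimension.

Bodineau, Gallagher and Saint-Raymond derived Brownian motion [BGS1] and the Ornstein–Uhlenbeck process [BGS2] in a dilute gas of hard spheres on a torus. Their atoms interact, which is more realistic. Their gas is close to equilibrium, and the mass ratio in [BGS2] is $o(\sqrt{\log\log N})$. Bodineau and Le Bris [BL] derived a diffusion with friction for a particle weakly coupled to a free gas in dimension at least four, by proving that recollisions are rare enough to be dropped. We know of no earlier derivation of friction in which a typical atom returns to the body a power of $M$ times.

Several of our tools have well-known ancestors.

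- Shadowing has long been used to compare noisy and deterministic hyperbolic systems [K, OW].
- Bounding a Dirichlet form by the total loss of entropy is the method of [GPV].
- The chaining in Lemma 6.2 is of a kind familiar for nonlocal Dirichlet forms [CS].
- Comparison with the system in which one particle is absent is used, in another form, in [BL].
- Our growth lemma follows [CM, DZ].

## 3. Plan of the proofs

### 3.1. General strategy

We first replace the mechanical system by an auxiliary process, in which particles that have long avoided the disk are periodically redrawn at random. An extremely small noise produces this resampling, by mixing, and shadowing then removes the noise. This is done in Section 4.

Resampling does not touch recolliding particles. Section 5 shows that their chains of recollisions are short. The other particles shake the disk too much for it to keep steering one particle back.

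Section 6 shows that short chains create no appreciable bias. The auxiliary process loses entropy whenever a departing particle is forgotten. The total loss is small, and this forces the density of the system to be almost insensitive to one kick of the disk. A recolliding particle differs from a fresh one only by the few kicks it has already delivered. It therefore arrives with almost the same density.

Section 7 derives the theorems by moment estimates.

### 3.2. Precise definitions

**Scales.** Put $K=M^\kappa$. We write $A\lesssim B$ if $A\le K^CB$ for large $M$, with an exponent $C$ depending only on $\alpha$ and $\rho_0$. The number $\kappa>0$ is chosen last, so small that these factors are beaten by the fixed negative powers of $M$ that occur below. We take $\varepsilon_0=\kappa/3$. A quantity is *negligible* if it is smaller than every negative power of $M$. Integer parts are omitted.

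Fix $\tau_0$ and a small $\delta_0<\operatorname{dist}(Q_0,\partial\mathcal D)$. Multiplicative constants $c,C$ may depend on them. Set
$$
T=\tau_0T_0,\qquad \bar v=KM^{-1/2},\qquad L=K^{14},\qquad t_k=kL.
$$
Both $\Lambda$ and $T$ are within a factor $K$ of $\sqrt M$. Moreover $\Lambda T\le KM$, $N\ll M$ and $K^C\bar v\ll r$. The intervals $(t_k,t_{k+1})$ are called *windows*.

The state of a particle is $x=(q,\theta,E)$. Its *free orbit* $\Phi^tx$ is its motion in $\mathcal D$ without the disk. For a set of states, $|\cdot|$ denotes the measure $dq\,d\theta$ at a given energy. Let $\mathbb B_Q$ be the ball of radius $2r$ about $Q$.

**The auxiliary process.** Let $\hat Q$ be the point nearest to $Q$ in a square lattice of mesh $\bar vL$. Let $\hat{\mathbb B}_Q$ be the ball of radius $r+4\bar vL$ about $\hat Q$, and put
$$
G(Q)=\{x:\ \Phi^{t}x\text{ avoids }\hat{\mathbb B}_Q\text{ for }-L\le t\le0\}.
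$$
Inside the windows the auxiliary process follows the mechanical flow. At time $t_k$, each particle in $G(Q(t_k))$ is *selected*. It is redrawn, independently and uniformly, from $G(Q(t_k))$ at the same energy. This operation preserves the Liouville measure.

**The region $\Omega$.** Let $e^{-U(E)}$ be the initial density of the energy. Then $U$ satisfies the same bounds as $W$. Let $S_0$ be the integer part of $\sum_iU(E_i(0))$, and put $S=\sum_iU(E_i)-S_0$.

We condition on the value of $S_0$. It suffices to consider values of probability at least $M^{-2}$, since the others have total probability $o(1)$.

Call $Q,V,E_1,\dots,E_N$ the *slow variables*. The region $\Omega$ is defined by the following conditions on them:

- $\operatorname{dist}(Q,\partial\mathcal D)\ge\delta_0/4$ and $|Q|\le M$;
- $|V|\le\bar v$ and $|S|\le K^4$;
- $\max_iU(E_i)\le K^5$, and the empirical averages of $s$, $s^3$ and $(1+|U|)^{2C_0}$ are within $r$ of their means under $\rho_0$.

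We kill the auxiliary process when it leaves $\Omega$. Normalize the Liouville measure $\mu$ by $\mu(\Omega)=1$.

Let $\mu_0$ be the probability measure under which $(Q,V)$ is uniform on
$$
\{\operatorname{dist}(Q,\partial\mathcal D)\ge\delta_0/8,\ |Q|\le 2M,\ |V|\le1\}
$$
and the particles are distributed as in A2–A3. Its density is proportional to $e^{-S}$, and $\mu_0(\Omega\cap\{0\le S<1\})\ge M^{-C}$. It follows that the initial density with respect to $\mu$ is at most $M^Ce^{K^4}$. Put $\rho_{\max}=e^{2K^4}$.

A Markov evolution that does not increase $\mu$ preserves upper bounds on the density. For any such evolution $X_t$, and any $\mathcal A\subset\{|S|\le2K^4\}\cap\operatorname{supp}\mu_0$,
$$
\mathbb P(X_t\in\mathcal A)\le\rho_{\max}\,\mu(\mathcal A)\le e^{5K^4}\mu_0(\mathcal A). \tag{3.1}
$$

Let $Y$ denote all coordinates other than $x_i$. Under the stationary measure, collisions of particle $i$ with the disk have intensity
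$$
d\mu_i=r\,w\,dt\,d\mathbf n\,d\theta\,dE\,dY, \tag{3.2}
$$
with the same normalization as $\mu$. This formula also holds in the postcollisional variables.

**Passages.** A *passage* is a maximal time interval that a particle spends in $\mathbb B_{Q(t)}$. A collision with the disk is *regular* if $w>C_1\bar v$, where $C_1$ is large, and *grazing* otherwise.

**Lemma 3.1.** *The following hold while the process is in $\Omega$.*

*(a) A regular collision is the only collision of its passage. The straight continuation of the incoming trajectory enters the disk only once during that passage.*

*(b) In any other passage, the collisions lie within time $Cr\bar v$ of each other and satisfy $\sum w\le C\bar v$.*

*Proof.* Let $v_n$ be the component of $v$ along $q-Q$. Between collisions,
$$
\dot v_n=\frac{v_\perp(v_\perp-V_\perp)}{|q-Q|}\ge\frac cr\qquad\text{whenever }|v_n|\le s_-/2.
$$
A collision requires $v_n\le\bar v$. It raises $v_n$ from $\langle V,\mathbf n\rangle-w$ to $\langle V,\mathbf n\rangle+w(M-1)/(M+1)$. So $v_n\ge-\bar v$ after the first collision, later collisions have $w\le2\bar v$, and none occurs once $v_n>\bar v$. This gives (b) and the first claim in (a).

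The straight continuation can re-enter the disk only if it leaves with $|v_n|\le\bar v$. The distance from $Q$ to its line would then grow from at most $r(1-cw^2)$ to at least $r(1-C\bar v^2)$ in time $O(rw)$. For large $C_1$ this is impossible at speed $\bar v$. ∎

A ray starting in $\mathbb B_Q$ is *returning* if its free orbit leaves $\mathbb B_Q$ and comes back within length $4s_+L$. The next lemma is proved in the Appendix.

**Lemma 3.2.** *Let $\operatorname{dist}(Q,\partial\mathcal D)\ge\delta_0/4$.*

*(a) At each point of $\mathbb B_Q$, the returning directions have measure $\lesssim r$.*

*(b) The states whose free orbits meet $\mathbb B_Q$ during $[-3L,3L]$ have measure $\lesssim r$. Those that meet it during both $[-L,0]$ and $[0,L]$ have measure $\lesssim r^2$.*

*(c) The states whose free orbits meet $\mathbb B_Q$ in each of the next $3K^5$ windows have measure at most $e^{-2K^5}$.*

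**Fresh and departing particles.** Call a path of the disk *admissible* if its speed is at most $\bar v$. Let $t_k\le t<t_{k+1}$, and let $x$ be a state at time $t$.

- The state belongs to $H_t(Q)$ if, for every admissible path with $Q(t)=Q$, its free orbit misses the disk during $[t_k,t)$ and lies in $G(Q(t_k))$ at time $t_k$.
- For $j>k$, it belongs to $F_t^j(Q)$ if, for every such path, its free orbit misses the disk during $(t,t_j]$ and is first selected at time $t_j$.

Along any admissible path, membership in $H$ propagates backward to time $t_k$, and membership in $F^j$ propagates forward to time $t_j$. The complement of $H_t(Q)$ has measure $\lesssim r$.

Times within $K\bar vL$ of some $t_k$ form the *layers*. A collision is *simple* if:

- it occurs outside the layers;
- $w\in[s_-/8,s_-/4]$;
- neither the outgoing ray nor the reversed incoming ray is returning.

The incoming state of a simple collision lies in $H_t$. Its outgoing state lies in $F_t^{k+2}$, because the particle cannot be selected at $t_{k+1}$ and has by then left every possible selection ball.

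Fix the slow variables and a time outside the layers. On the set $w\in[s_-/8,s_-/4]$, the map $(\mathbf n,\theta)\mapsto p$ covers an annulus twice, with Jacobian bounded above and below. At fixed $\mathbf n$, the outgoing direction has derivative close to $-1$ in $\theta$. By Lemma 3.2(a), we obtain the following property.

**(D)** On this set, the image of $w\,d\mathbf n\,d\theta$ under $p$ has density at most $C$. Simple collisions contribute density at least $c$ on the annulus, outside a set of area $\lesssim r$.

### 3.3. Key technical results

Let $t_*$ be the first $t_k$ with $t_k\ge T$ or $\operatorname{dist}(\hat Q(t_k),\partial\mathcal D)\le\delta_0/2$.

**Proposition 3.3 (Shadowing).** *Suppose that the auxiliary process stays in $\Omega$ until $t_*$ with probability tending to one. Then it can be coupled with the mechanical system so that the two paths of $(Q,\sqrt MV)$ on $[0,t_*]$ are uniformly close in probability.*

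**Proposition 3.4 (Chains of recollisions).** *There is $n_0\lesssim1$ with the following property. Let $g$ be a function on the regular collisions of particle $i$ in $[0,T]$ whose postcollisional states lie in $\Omega$. Assume $0\le g\le2\rho_{\max}$ and $\int g\,d\mu_i\le M$, and start the process from $g\,d\mu_i$. Then the trajectories on which particle $i$ has $n_0$ further regular collisions before selection, killing and time $T$ have negligible measure.*

**Proposition 3.5 (Molecular chaos).** *Start the auxiliary process just before a resampling time, from a density $\rho\le\rho_{\max}$ of mass at most one. Let $\varphi_i$ be functions of time, the slow variables and $(\mathbf n,\theta)$, with*
$$
|\varphi_i|\le w,\qquad \Big|\int\varphi_i\,d\lambda\Big|\le rM^{-1/2}.
$$
*Then, up to the earlier of $T$ and the killing time,*
$$
\Big|\,\mathbb E\Big[\sum_i\ \sum_{\text{collisions of }i}\varphi_i-\int dt\sum_i\int\varphi_i\,d\lambda\Big]\Big|\lesssim\sqrt{rM}.
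$$
*A collision that causes the killing is included in the sum.*

There are about $M$ collisions. The relative error is thus about $\sqrt r\,M^{-1/2}$, which is smaller than the friction.

## 4. Shadowing

### 4.1. Noise and resampling

Put $\eta=e^{-K^6}$. A *perturbation* adds to $(q,\theta)$, for each particle, an independent vector with a fixed smooth density rescaled to the ball of radius $\eta$. Divide each window into $K^7$ intervals of length $K^7$. Apply a perturbation at the beginning and at the end of each interval.

The mechanical motion with these perturbations is the *noisy mechanical process*. We kill it if a particle is moved into a scatterer or the disk, if $|V|>2\bar v$, if $Q$ comes within $\delta_0/8$ of a wall, or if a speed leaves $(s_-,s_+)$.

Fix a ball $\hat{\mathbb B}$ and a speed. Let $k(x,y)$ be the transition density, over one window, of a single noisy free particle killed on meeting $\hat{\mathbb B}$. Put
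$$
k_-(x)=\int k\,dy,\qquad k_+(y)=\int k\,dx,\qquad \bar k=\iint k.
$$
The *noisy auxiliary process* has one more rule. At $t_k$, each particle that avoided $\hat{\mathbb B}_{Q(t_k)}$ throughout the preceding window is redrawn from $k_+/\bar k$.

**Lemma 4.1.** *The two noisy processes can be coupled so that their slow variables agree up to time $T$, except with negligible probability.*

*Proof.* Let $\mathcal S=\mathcal D\times S^1$. By [BDL, Corollary 1.3], Lipschitz functions $A,B$ on $\mathcal S$ satisfy
$$
\Big|\int A\cdot B\circ\Phi^t-\frac1{|\mathcal S|}\int A\int B\Big|\le C\|A\|_{\rm Lip}\|B\|_{\rm Lip}\,e^{-ct}.
$$
Let $k_1$ be the transition density for one of the $K^7$ intervals, so that $k$ is its $K^7$-th iterate. Applying the mixing bound to the two noise densities gives
$$
0\le k_1\le|\mathcal S|^{-1}+\eta^{-C}e^{-cK^7}.
$$
Also $\iint k_1\ge|\mathcal S|-CrK^7$. Hence $k_1-|\mathcal S|^{-1}$ has Hilbert–Schmidt norm $o(1)$.

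The first singular value of $k_1$ is at most one, and the second is $o(1)$. So the exterior square of $k_1$ has norm at most $e^{-2}$. Since $k_1$ is bounded, iteration gives
$$
|k(x,y)k(x',y')-k(x,y')k(x',y)|\le Ce^{-2K^7}.
$$
Integrate in $x',y'$ and use $\bar k\ge|\mathcal S|/2$. The laws $k(x,\cdot)/k_-(x)$ and $k_+/\bar k$ differ in total variation by at most $e^{-K^7}/k_-(x)$.

Now fix the state at the start of a window. Condition on $\hat Q$ at its end, on the set $I$ of particles that avoid the corresponding ball, and on the motion of all other bodies. The disk stays inside this ball, so the particles in $I$ do not affect that motion. Their endpoints are therefore independent, with laws $k(x_i,\cdot)/k_-(x_i)$.

For a given ball, particle $i$ avoids it with probability $k_-(x_i)$. Summing over balls, particles and windows bounds the coupling error by $M^Ce^{-K^7}$. ∎

### 4.2. Orbits as level sets

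Put $\Delta=e^{-K^5}$. Divide time into steps of length $\Delta$, with an extra step of length zero for each perturbation. Regard a particle selected at $t_k$ as dying at that time. Regard its replacement as born at $t_{k-1}$ and moving outside the selection ball until $t_k$.

A *pattern* specifies $t_*$, the points $\hat Q(t_k)$ and the list of selections. For a fixed pattern, let $z$ list the states of all bodies at the ends of all steps. Let $\mathcal R(z)$ have the following components:

- $z_{j+1}-\Phi_j(z_j)$, where $\Phi_j$ is the mechanical flow of the bodies present in step $j$;
- for each selection, the energy at birth minus the energy at the corresponding death.

On this pattern the auxiliary process has law $\omega(z)\,\delta(\mathcal R(z))\,dz$. Here $\omega$ is the product of the unconditioned initial density, the indicator of the pattern, and a factor $1/|G|$ for each selection.

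For the noisy auxiliary process, replace $\delta(\mathcal R)$ by $\delta(\mathcal R-\xi)$, replace $|G|$ by $\bar k$, and average over the perturbations $\xi$. The two mechanical processes have the same description with no selections.

Call an orbit *nondegenerate* if the following hold.

1. No two particles come within $\Delta$ of the disk in the same step.
2. Whenever a particle is within $\Delta$ of a wall, the disk or the circle bounding the current selection ball, its relative normal speed is at least $\Delta$.
3. At the ends of steps, no particle is within $\Delta^2$ of these curves.
4. The points $Q(t_k)$ are at distance at least $\Delta$ from the discontinuities of $Q\mapsto\hat Q$. The initial state of the disk is at distance at least $\Delta$ from the boundary of the ball in A3.

A failure of conditions 1–3 forces the state at one of the $O(T/\Delta)$ ends of steps into a set of $\mu_0$-measure at most $M^C\Delta^2$. Here we take a union over all possible selection balls. A failure of condition 4 has measure at most $M^C\Delta$ at each relevant time.

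By (3.1), degeneracy while $|S|\le2K^4$ has negligible probability, both for the auxiliary process and for the noisy mechanical process. For a new particle between its birth and $t_k$, the same conclusion follows from its bounded density.

**Lemma 4.2.** *Let $|\xi|,|\xi'|\le\sqrt\eta$. There is an injective map from the nondegenerate orbits in $\mathcal R^{-1}(\xi)$ into $\mathcal R^{-1}(\xi')$ that preserves the pattern and moves points by at most $\eta^{1/4}$. It carries $\delta(\mathcal R-\xi)\,dz$ to the restriction of $\delta(\mathcal R-\xi')\,dz$ to its image, up to a factor $1+O(\eta^{1/4})$.*

*Proof.* Let $A$ denote quantities of the form $\Delta^{-C}$. The dimension of $z$ is at most $A$. In a ball of radius $1/A$ about a nondegenerate orbit, the pattern is constant and $\mathcal R$ has $C^2$ norm at most $A$. We claim that every covector $\zeta$ satisfies
$$
|\zeta|\le A\,|(D\mathcal R)^{T}\zeta|. \tag{4.1}
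$$

Use Cartesian coordinates, with $Q$ and $V$ multiplied by $\sqrt M$. This costs a factor $A$ and an error $O(A\sqrt\eta)|\zeta|$, which can be absorbed. Each $\Phi_j$ is now a symplectic map given by a semi-dispersing billiard.

The symplectic form turns the component $\zeta_j$ into a tangent vector at the end of step $j$. Transport this vector through the step by the linearized flow. We obtain a field $(dq,dv)$ along the orbit. The components of $(D\mathcal R)^T\zeta$ become the following *defects*:

- the jumps of the field between steps;
- its values at the initial and final times;
- at a death and the corresponding birth, its deviations from $(\pm\gamma v,0)$, where $\gamma$ is the component of $\zeta$ belonging to that selection.

Let $a$ be the sum of the norms of the defects. Let $b$ be the largest norm of the field at the ends of steps.

At a collision in a semi-dispersing billiard, $|dq|$ is unchanged and $\langle dq,dv\rangle$ does not decrease [SC]. In free flight, $\langle dq,dv\rangle$ grows at rate $|dv|^2$. This form vanishes on the vectors $(\gamma v,0)$. Therefore
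$$
\int|dv|^2\,dt\le Cab.
$$
By condition 3, $|dv|\le A(\sqrt{ab}+a)$ at all ends of steps.

Now go backward from the final time, where $|dq|\le a$. The norm of $dq$ for the $N+1$ bodies of the process changes only through $dv$ and the defects. At a selection, the vector $dq$ of the new particle is replaced by that of the old one. Both have length $|\gamma|s$, up to errors of the same kind. Hence $b\le A(\sqrt{ab}+a)$, which proves (4.1).

The bound (4.1) persists in a ball of radius $1/A$. There consider the vector field
$$
(D\mathcal R)^T\big(D\mathcal R\,(D\mathcal R)^T\big)^{-1}(\xi'-\xi).
$$
Its norm and divergence are at most $A\sqrt\eta$. Its time-one map is injective and adds the constant $\xi'-\xi$ to $\mathcal R$. This is the required map. ∎

### 4.3. Proof of Proposition 3.3

Lemma 4.2 also applies to one free particle on one window, with an extra equation fixing its initial energy. The initial time is then treated as a birth. This shows that $\bar k$ exceeds $|G|$ by at most a negligible amount. Furthermore, $|G|$ is Lipschitz in the speed, with constant $CL$.

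Apply Lemma 4.2 to the auxiliary process, taking $\xi=0$ and $\xi'$ equal to a realization of the perturbations. The logarithm of the initial density has gradient at most $M^C$ near the orbits in question, and there are at most $NT$ selections. So the noisy weight of each image is at least $1-o(1)$ times the original weight.

The nondegenerate orbits that survive until $t_*$ have total probability $1-o(1)$. We have therefore coupled the auxiliary and noisy auxiliary processes. Lemma 4.1 passes to the noisy mechanical process. That process inherits the bounds on the slow variables, so it is nondegenerate with probability $1-o(1)$. A second application of Lemma 4.2, with $\xi'=0$, removes the noise.

The coupled orbits are $2\eta^{1/4}$-close at the ends of steps, and $V$ changes by $O(1/M)$ within a step. ∎

## 5. Chains of recollisions

Fix a particle $i$. Write $y=(Q,V)$ and put
$$
d=\frac{\sqrt\Lambda}M,\qquad \chi=\frac14+\alpha<\frac12,\qquad c_0=\frac{\delta_0}{100s_+},\qquad m_0=r^{-1/10},\qquad h_0=\frac{m_0}\Lambda.
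$$
The layers are much shorter than $h_0$. Since $\alpha<1/4$, we also have $K^Cd\ll1/N$.

Multiples of $1/\Lambda$ are *grid times*, and the intervals between them are *slots*. We take the $t_k$ to be grid times. For a duration $h$ we write $m=\Lambda h$. An *$h$-box* is the product of a square of side $h\sqrt m/M$ in $Q$ and a square of side $\sqrt m/M$ in $V$. Its volume is $m^4/(\Lambda^2M^4)$.

### 5.1. Typical states

At a grid time $t'$, predict the motion by letting the disk and each particle move uniformly. For particle $j$, define:

- $b_j$, the least predicted distance to the center of the disk;
- $t'+u_j$, the predicted time of entry into the disk, or of closest approach if $b_j\ge r$;
- $p_j$, the predicted impulse, with $p_j=0$ if $b_j\ge r$ or $u_j<0$.

Call the particle *approaching* if $b_j\le r+1/\Lambda$ and $-1/\Lambda\le u_j\le4c_0$. A state in $\Omega$ is *typical* if it has the following properties.

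- **(T1)** Each slot contains the predicted times of $\lesssim1$ approaching particles.
- **(T2)** $\big|\sum_{0\le u_j\le h}p_j\big|\lesssim\sqrt m$ for $1/\Lambda\le h\le4c_0$.
- **(T3)** The number of approaching particles with $|b_j-r|\le1/N$ is $\lesssim1$.
- **(T4)** The number of particles outside $H_{t'}$ is $\lesssim\Lambda$. Among them, $\lesssim1$ are approaching with $u_j\le h_0$.
- **(T5)** The second set in Lemma 3.2(b) contains $\lesssim r\Lambda$ particles. The set in Lemma 3.2(c) contains none.

Under $\mu$, given the slow variables, the particles are independent and uniform. The expected counts in (T1), (T3), (T5) and the first part of (T4) have the stated orders. The sum in (T2) has mean $O(m\bar v)\lesssim1$ and variance $O(m)$.

For the second part of (T4), such a particle must be within $C/\Lambda$ of the disk, or have a returning backward ray, or have been within $r+7\bar vL$ of $Q$ at the start of the window. The expected numbers in these three classes are $O(1)$, $\lesssim m_0r$ and $O(\Lambda\bar vL)$.

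Bernstein's inequality now shows that, for suitable implied exponents,
$$
\mu(\text{atypical states})\le e^{-K^5}. \tag{5.1}
$$

**Lemma 5.1.** *Let the state at $t'$ be typical and $1/\Lambda\le h\le3c_0$. Suppose that there is no killing or resampling in $(t',t'+h)$. Then*
$$
\begin{aligned}
M\,[V(t'+h)-V(t')]&=\sum_{0\le u_j\le h}p_j+O(K^Cm^\chi),\\
\frac Mh\,[Q(t'+h)-Q(t')-hV(t')]&=\sum_{0\le u_j\le h}\Big(1-\frac{u_j}h\Big)p_j+O(K^Cm^\chi).
\end{aligned}
$$

*Proof.* Suppose that the disk stays within $\beta\ll1/\Lambda$ of its predicted position. Then only approaching particles can hit it.

At the first collision of particle $j$, the predicted distance is within $\beta$ of $r$, and before then it was at least $r-\beta$. A chord of depth $\beta$ has length $O(\sqrt{r\beta})$. Together with Lemma 3.1, this shows that the collisions of particle $j$ occur within $O(\sqrt{r\beta}+r\bar v)$ of $t'+u_j$. Their total impulse is $p_j+O(\sqrt{\beta/r}+\bar v)$. This includes particles with $u_j<0$, which are receding and can only graze.

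Likewise, a predicted collision that fails to occur either has $p_j=O(\sqrt{\beta/r})$ or lies within $O(\sqrt{r\beta})$ of the end of the interval. By (T1), the true and predicted total impulses differ at all times by
$$
\lesssim m\big(\sqrt{\beta/r}+\bar v\big)+\Lambda\sqrt{r\beta}+1.
$$

Take $\beta=K^{C'}h\sqrt m/M$. Since $m\lesssim\sqrt M$, the last bound is $\lesssim K^{C'/2}m^\chi$, with implied exponent independent of $C'$. For large $C'$, this and (T2) keep the deviation below $\beta/2$. By continuity it never reaches $\beta$. This proves the first formula, and integration gives the second. ∎

We will use the following consequence repeatedly, splitting intervals when necessary.

**(C)** If all states at grid times are typical, then over a duration $1/\Lambda\le h\lesssim1$ the disk stays in a $K^C$-dilated $h$-box around its uniform motion.

### 5.2. Spreading of the disk

Call a particle $j\ne i$ *hidden* at time $t$ if it lies in $H_t(Q(t))$. Let $\mathcal F_t$ contain the whole history up to $t$, except for the positions and directions of the currently hidden particles since the last resampling. These $\sigma$-fields increase with $t$.

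After the first resampling, the hidden particles are independent and uniform on $H_t(Q(t))$, given $\mathcal F_t$. Indeed, they were uniform on $G$ at the start of the window, they have not affected the other bodies since, and the free flow preserves volume.

Typicality is not $\mathcal F_t$-measurable, so we use the following convention in this section. Kill the process at the first grid time $t$ when
$$
\mathbb P(\text{some grid state up to }t\text{ was atypical}\mid\mathcal F_t)>\tfrac12.
$$
By Doob's inequality, this costs at most twice the probability of meeting an atypical state. When bounding an $\mathcal F_t$-event on which the process survives, we may assume typical states at the cost of a factor two. Every $\mathcal F_t$-measurable consequence of typicality then holds surely. All events below include survival through the next grid time.

**Lemma 5.2.** *Let $t'$ and $t\ge t'+c_0/2$ be grid times, and let $\Pi$ be an $h_0$-box. Then*
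$$
\mathbb P(y(t)\in\Pi\mid\mathcal F_{t'})\lesssim\operatorname{vol}(\Pi)/d^4.
$$

*Proof.* We first treat one change of scale. Let $h_0\le h'\le h\le c_0$ and $m'=\Lambda h'\ge m^{2(1+\chi)/3}$. Suppose that there is no resampling in $(t-h,t-h')$. We claim that, given $\mathcal F_{t-h}$, the point $y(t-h')$ lies in a prescribed $K^C$-dilated $h'$-box with probability $\lesssim(m'/m)^4$.

This is trivial if $h'>h/2$. Otherwise put $h''=h-h'$, predict from time $t-h$, and define
$$
Z_j=\big((1-u_j/h'')\,p_j,\ p_j\big)\,\mathbf 1_{0\le u_j\le h''}.
$$
By Lemma 5.1, the sum of $Z_j$ over hidden particles must lie in a known box with sides $\lesssim m'^{3/2}/m$ and $\lesssim\sqrt{m'}$. Our condition on $m'$ makes both of these at least $m^\chi$.

There are at least $N/2$ hidden particles. Their vectors $Z_j$ are independent, bounded, and zero with probability at least $1/2$. By (D), $\mathbb E\langle\xi,Z_j\rangle^2\ge crh|\xi|^2$. So the characteristic function of the sum has modulus at most $e^{-cm|\xi|^2}$ for $|\xi|\le c$.

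Esseen's inequality [E] bounds the probability of any unit cube by a constant times the integral of this modulus over $|\xi|\le c$. This gives $C/m^2$, and the claim follows.

Now choose $h_0<h_1<\dots<h_J=c_0/2$ so that consecutive scales satisfy the condition above. If a resampling time intervenes, insert it as one more scale. The number $J$ depends only on $\alpha$.

By (C), the event $y(t)\in\Pi$ places each $y(t-h_j)$ in a prescribed dilated $h_j$-box. Multiplying the conditional bounds gives $\lesssim(m_0/\Lambda)^4=\operatorname{vol}(\Pi)/d^4$. ∎

**Lemma 5.3.** *Given $\mathcal F_{t'}$, the probability that some particle has a grazing collision in $[t'+c_0,t'+3c_0]$ is $\lesssim M^{\alpha-1/4}+M^{-1/8}$.*

*Proof.* By (C), such a particle has $|b_j-r|\lesssim d$. Here the prediction is made at $t'$, or at the resampling time if the particle has been redrawn since. The expected number of hidden particles with this property is $\lesssim Nd\lesssim M^{\alpha-1/4}$.

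By (T3), there are $\lesssim1$ other candidates. Their lines and predicted times are known. A grazing collision occurs within time $\lesssim\sqrt d$ of the predicted time, and $Q$ is then at distance $r+O(\bar v^2)$ from the line.

At the grid time nearest to the predicted one, $Q$ must therefore lie in one of two strips of width $\lesssim\bar v\sqrt d\lesssim M^{-7/8}$. The other three coordinates of $y$ range over intervals of length $\lesssim d$. By Lemma 5.2, this has probability $\lesssim M^{-7/8}/d\lesssim M^{-1/8}$. ∎

### 5.3. A bound on the density

Call a slot *smoothing* if it contains exactly two collisions with the disk, one in its first third and one in its last third. Both must have $w\in[s_-/8,s_-/4]$ and involve particles hidden at the beginning of the slot.

**Lemma 5.4.** *Given the past, an interval of length $h_0$ contains a smoothing slot except with negligible probability.*

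*Proof.* Choose a subinterval of length $h_0/3$ that meets no layer, and predict from its beginning. By the proof of Lemma 5.1, the errors in collision times are $o(1/\Lambda)$ and the errors in impulses are $o(1)$.

Group the slots into triples. By (T4), all but $\lesssim1$ triples contain no predicted time of an approaching particle that is not hidden. Reveal the hidden approaching particles triple by triple. By (T1), at least $N/4$ particles remain unrevealed throughout.

At each stage the following event has conditional probability at least $c$. The triple contains exactly two predicted times, well inside the first and last thirds of its middle slot. Their values of $w$ are well inside the required range, and their backward rays are not returning.

On this event the middle slot is smoothing. The probability that it never occurs is at most $e^{-cm_0}$. ∎

**Lemma 5.5.** *Let $t\ge t'+c_0$. Restrict to the event that $[t-h_0,t]$ contains a smoothing slot and no grazing collision. Given $\mathcal F_{t'}$, the law of $y(t)$ on this event has density $\lesssim r^{-1/2}d^{-4}$.*

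*Proof.* Fix the slot, the information at its beginning, and the two hidden particles. By (D), their collision times and impulses have joint density at most $Cr^2$.

For fixed collision times, the value of $y$ at the end of the slot is affine in the two impulses, with determinant at least $c/(\Lambda^2M^4)$. Integrating over the times gives density at most $Cr^2M^4$ for this value of $y$. The bound holds conditionally on all other particles.

Fix the states of those particles as well. If a resampling time intervenes, also fix $\hat Q$, which has at most four possible values, and the new draws. Every particle that can hit the disk before $t$ now arrives along a prescribed straight trajectory.

The map from the end of the slot to $y(t)$ is injective on the paths without grazing collisions. Indeed, by Lemma 3.1(a), the collisions are exactly the entries of these straight trajectories into the disk. We can recover the path backward by undoing the impulse at each entry.

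In the frame of an incoming particle, the center of the disk crosses a circle and its normal velocity is multiplied by $(M-1)/(M+1)$. This multiplies phase volume by the square of that number. There are at most $N\ll M$ collisions, so the whole map has Jacobian at least $1/2$.

Sum over the $N^2$ pairs and the $m_0$ slots. Given the information at the last grid time before $t-h_0$, the density is at most $Cm_0\Lambda^2M^4$.

By (C), a given value of $y(t)$ requires the value of $y$ at that grid time to lie in a dilated $h_0$-box. Lemma 5.2 now bounds the density by $K^Cm_0^5/d^4$, and $m_0^5=r^{-1/2}$. ∎

### 5.4. Proof of Proposition 3.4

Stop the process at the $n_0$-th further regular collision, at selection, at killing or at time $T$. On any trajectory, at most $n_0$ starting collisions give a stopped process that is still running at a given grid time. So the density at that time is at most $2n_0\rho_{\max}$. By (5.1), atypical states have negligible total measure, and we may use the convention of Section 5.2.

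Successive passages are separated by a time bounded below, so there are at most $CL$ regular collisions before the first resampling. Put $n=\lceil2/\alpha\rceil$. We will show that, given the history up to a later regular collision, the probability of $n+1$ more is at most $1/2$. Then $n_0=CL+(n+1)K$ has the required property.

By (T5), a particle that does not collide is selected within time $\lesssim1$. Thus, unless it grazes, particle $i$ completes these collisions within time $\lesssim1$. By (C), during this time $y$ stays within $K^Cd$ of one uniform motion, and the disk stays inside one fixed ball $\mathbb B$ of radius $2r$.

After each regular collision, the free orbit of particle $i$ is known. So are its $\lesssim1$ relevant crossings of $\mathbb B$, and each begins at least $10c_0$ later. By Lemmas 5.3 and 5.4, at a cost $o(1)$ we may assume the following:

- no grazing collision occurs within $c_0/2$ of these crossings;
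- every interval of length $h_0$ near them contains a smoothing slot.

Let $y_j\in\mathbb R^4$ describe the uniform motion of the disk just before the $j$-th collision. We use as coordinates its velocity and its position extrapolated to the starting time.

Given the previous collision and the choice of crossing, the collision time is a known function $t(y_j)$. Partition $\mathbb R^4$ into sets on which $t(\cdot)$ is nearly constant. On each set, apply Lemma 5.5 at a fixed time just before $t(\cdot)$. Refining the partition shows that $y_j$ has conditional density $\lesssim r^{-1/2}d^{-4}$.

Hence $(y_1,\dots,y_n)$ has density $\lesssim r^{-n/2}d^{-4n}$, supported in a cube of side $\lesssim d$.

Fix the first crossing and all coordinates except the position in $y_1$ transverse to the incoming particle. By Corollary A.3, the values of that coordinate for which all $n$ collisions can occur have measure $\lesssim r^n$. The probability in question is therefore at most
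$$
o(1)+K^Cr^{n/2}/d=o(1).\qquad∎
$$

## 6. Entropy and molecular chaos

Let $\rho_t$ be the density of the killed process in Proposition 3.5. It vanishes outside $\Omega$ and is at most $\rho_{\max}$. Put
$$
D(a,b)=\big(\sqrt{1+a}-\sqrt{1+b}\,\big)^2.
$$

### 6.1. Forgetting the departing particles

Let $\mathcal G_t$ be the $\sigma$-field on phase space that records the slow variables and the following data for each particle. If the particle lies in some $F_t^j(Q)$, only the index $j$ is recorded. Otherwise its exact state is recorded.

Suppose that two states have the same $\mathcal G_t$-data. A particle in $F_t^j$ does not interact before $t_j$, and at $t_j$ it is redrawn. We therefore have the following property.

**(L)** The two killed processes can be coupled to have the same collisions with the disk, and the same $\mathcal G_{t'}$-data at all later times $t'$.

The same holds for the finer $\sigma$-field $\mathcal G_t^i$ that always records particle $i$ exactly. Let $\bar\rho_t=\mathbb E_\mu[\rho_t\mid\mathcal G_t]$.

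**Lemma 6.1.** *For any partition of the time interval,*
$$
\sum_{[t,t']}\mathbb E_\mu\, D\big(\bar\rho_t(X_t),\bar\rho_{t'}(X_{t'})\big)\le CK^4,
$$
*where $X$ is the stationary auxiliary process without killing.*

*Proof.* Let $\Theta(a)=(1+a)\log(1+a)$. Let $\tilde\rho$ equal $\bar\rho_t(X_t)$ if $X$ stays in $\Omega$ during $[t,t']$, and zero otherwise. By (L), $\bar\rho_{t'}(X_{t'})$ is the conditional expectation of $\tilde\rho$ given the $\mathcal G_{t'}$-data of $X_{t'}$.

We have $\Theta(a)\ge D(a,0)$ and
$$
\Theta(a)-\Theta(b)-\Theta'(b)(a-b)\ge D(a,b).
$$
Apply the first inequality to the killing and the second to the conditional expectation. Since $\sqrt D$ is a metric,
$$
\int\Theta(\bar\rho_t)\,d\mu-\int\Theta(\bar\rho_{t'})\,d\mu\ge\tfrac12\,\mathbb E_\mu\, D\big(\bar\rho_t(X_t),\bar\rho_{t'}(X_{t'})\big).
$$
The integrals on the left are nonnegative. The initial one is at most $2\log(1+\rho_{\max})$. ∎

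### 6.2. The density seen by a fresh particle

At fixed $Y$ and $E$, the density $\rho_t$ is constant on $\{x_i\in H_t(Q)\}$. This is true just after resampling. It remains true later, because particle $i$ has not affected the others since then. Denote this constant by $f_t(Y,E)$, and regard it as a function on all of phase space. Then
$$
0\le f_t\le\rho_{\max},\qquad \int f_t\,d\mu\le2.
$$
Let $\bar f_t=\mathbb E_\mu[f_t\mid\mathcal G_t^i]$. We suppress the index $i$. At a collision of particle $i$, the subscripts $-$ and $+$ denote values just before and just after it.

**Lemma 6.2.** *Integrating over collisions outside the layers,*
$$
\sum_i\int D(\bar f_-,\bar f_+)\,d\mu_i\le CK^4.
$$

*Proof.* For $t_k<t<t_{k+1}$, let $\bar g_t(Y,E)$ be the value of $\bar\rho_t$ on $\{x_i\in F_t^{k+2}\}$. Consider a short time step whose only collision with the disk is a simple collision of particle $i$. At the beginning of the step, $\bar\rho$ equals $\bar f$. At its end, $\bar\rho$ equals $\bar g$. These events are disjoint for different $i$.

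Apply Lemma 6.1 to a uniform partition, average over its offset, and let the mesh tend to zero. The functions $\bar f,\bar g$ are bounded and measurable in $(t,Y,E)$. Their compositions with short pieces of a volume-preserving flow converge to them in measure. By (3.2) and Fatou's lemma,
$$
\sum_i\int_{\rm simple}D(\bar f_-,\bar g_+)\,d\mu_i\le CK^4. \tag{6.1}
$$

Now fix $t$, $Q$, the other particles, and the energy $E+M|V|^2/2$. This energy is conserved in the collision, so $\bar f$ and $\bar g$ become functions of $V$ alone. For $V$ within $C/M$ of the values allowed in $\Omega$, put
$$
J(V)=\int_{\rm simple}D\big(\bar f(V),\bar g(V+p/M)\big)\,w\,d\mathbf n\,d\theta.
$$

Suppose $|V_1-V_2|\le c/M$. By (D), simple collisions from $V_1$ and from $V_2$ reach a common set of velocities of area at least $c/M^2$. Averaging the triangle inequality over that set gives
$$
D(\bar f(V_1),\bar f(V_2))\le C\,[J(V_1)+J(V_2)].
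$$

An arbitrary collision has $|V_--V_+|\le C/M$. Join these two velocities by boundedly many such steps, and average each intermediate point over a small ball. This gives
$$
D(\bar f_-,\bar f_+)\le C\Big[J(V_-)+J(V_+)+M^2\int_{|V-V_+|\le C/M}J(V)\,dV\Big].
$$

Both marginals of $\mu_i$ in $(t,Y,E)$ are bounded by $Cr\,dt\,dY\,dE$. Translation of $V$ at fixed total energy preserves $dV\,dE$. Hence the integral of the right side is bounded by a constant times (6.1). ∎

### 6.3. Proof of Proposition 3.5

**Grazing collisions.** By (T3) and (C), a trajectory with typical states has $\lesssim T$ passages that contain grazing collisions. By Lemma 3.1, each contributes $O(\bar v)$. Any trajectory has at most $CNT$ passages, and atypical states have negligible probability. So grazing collisions contribute $\lesssim1$ to the expected sum. They also contribute $\lesssim1$ to the time integral.

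We may therefore restrict $\varphi_i$ to regular collisions. The expected sum is then $\sum_i\int\rho_-\varphi_i\,d\mu_i$.

**The main term.** Replacing $\rho$ by $f$ in this expression gives exactly
$$
\mathbb E\int dt\sum_i\mathbf 1_{x_i\in H_t}\,\frac{2\pi(|\mathcal D|-\pi r^2)}{|H_t|}\int\varphi_i\,d\lambda.
$$
By Lemma 3.2(b) and (T4), this differs from the time integral in the proposition by $\lesssim r\Lambda TM^{-1/2}\lesssim r\sqrt M$. It remains to estimate the contribution of $\psi=\rho-f$.

**The evolution of $\psi$.** Between collisions of particle $i$ with the disk, both $\rho$ and $f$ are transported by the killed flow. Resampling of the other particles acts on both in the same way. When particle $i$ is selected, $\psi$ becomes zero.

Thus $\psi$ is transported by the killed process and removed at selections of particle $i$. It has three sources.

1. Its initial value, which is supported outside $G$.
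2. At each collision of particle $i$ with postcollisional state in $\Omega$, the source $f_--f_+$. This is because $\rho$ does not change along the trajectory.
3. At each resampling time, a source on the complement of $G$, equal to minus the mean of $\psi$ over $G$. The mean is taken after the other particles have been resampled. This source accounts for the change of $f$.

By (L), we may replace every source by its conditional expectation given $\mathcal G_t^i$. Let $I_1,I_2,I_3$ be the resulting $L^1$ norms, summed over time and over $i$. Let $I_1',I_2'$ be the parts that can lead to another collision before selection.

**The initial source.** A particle that avoids $\mathbb B_Q$ during the first window is selected at its end. By Lemma 3.2(b), (T4) and (T5),
$$
I_1\lesssim\Lambda,\qquad I_1'\lesssim r\Lambda.
$$

**The collision source.** Another collision can precede selection only if the present one is grazing or its outgoing ray is returning. Given the slow variables on either side of the collision, these collisions form a fraction $\lesssim r$ of the flux.

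Outside the layers, use
$$
|\bar f_--\bar f_+|\le D+2\sqrt{D\,(1+\bar f_+)},\qquad D=D(\bar f_-,\bar f_+).
$$
Over postcollisional states in $\Omega$ we have $\sum_i\int(1+\bar f_+)\,d\mu_i\lesssim\Lambda T\lesssim M$. On the exceptional collisions this bound gains a factor $r$, because $\bar f_+$ does not depend on $\mathbf n$ or on the outgoing direction.

The layers occupy a fraction $\lesssim M^{-1/2}$ of the time. There we bound $|\bar f_--\bar f_+|$ by $\bar f_-+\bar f_+$. Lemma 6.2 and the Cauchy–Schwarz inequality now give
$$
I_2\lesssim\sqrt M,\qquad I_2'\lesssim\sqrt{rM}.
$$

**The resampling source.** Each unit of source mass is removed at most once, and the complement of $G$ has measure $\lesssim r$. Hence $I_3\lesssim r(I_1+I_2+I_3)$. Since $I_3$ is finite, $I_3\lesssim r\sqrt M$.

**Conclusion.** Trace $\psi$ backward from a regular collision. Stop at the last selection, at the initial time, or at the $n_0$-th previous regular collision, whichever is reached first. Each source is counted at most $n_0$ times. Therefore
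$$
\sum_i\Big|\int\psi_-\varphi_i\,d\mu_i\Big|\le Cn_0\,(I_1'+I_2'+I_3)+C\sum_i\int(\rho_-+f_-)\,P\,d\mu_i,
$$
where $P$ is the probability of $n_0$ further regular collisions before selection, killing and time $T$.

A particle has at most $CT$ regular collisions, so $\rho_-+f_-$ has mass at most $CT\le M$ on them. By Proposition 3.4 the last term is negligible. The other term is $\lesssim\sqrt{rM}$. ∎

## 7. Moment estimates

We now stop the auxiliary process when it leaves $\Omega$, instead of killing it. Let $g$ be a function of time and the slow variables. Suppose that its jump $[g]$ at a collision satisfies
$$
\big|[g]\big|\lesssim wM^{-1/2},\qquad \Big|\int[g]\,d\lambda\Big|\lesssim r/M.
$$
Put $\mathcal Lg=\partial_tg+\langle V,\nabla_Qg\rangle+\sum_i\int[g]\,d\lambda$.

Conditioning on an event of probability at least $e^{-K}$, determined before the resampling at $t_k$, keeps the density below $\rho_{\max}$. Proposition 3.5 applies to every such event. Hence, outside a negligible event, and simultaneously for all $t_k<t_l\le T$,
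$$
\Big|\,\mathbb E\Big[g(t_l)-g(t_k)-\int_{t_k}^{t_l}\mathcal Lg\,dt\ \Big|\ \text{history before }t_k\Big]\Big|\lesssim\sqrt r. \tag{7.1}
$$
All terms are stopped at the exit time.

### 7.1. The process stays in $\Omega$

For $g=M|V|^2$, (1.3) gives $\mathcal Lg\le C\Lambda/M$. So $\mathbb E\,g(T)\le CK$, and an exit through $|V|>\bar v$ has probability $O(1/K)$.

At a collision, $[E]=-\langle V,p\rangle-|p|^2/(2M)$. Thus $|[E]|\le C\bar vw$ and $|\int[E]\,d\lambda|\le Cr\bar v^2$. Taylor's formula and the bound on the average of $(1+|U|)^{2C_0}$ give
$$
\mathcal LS^2\le C(|S|+1)\Lambda\bar v^2.
$$
So $\mathbb E\,S^2(T)\le CK^7$, and an exit through $|S|>K^4$ has probability $O(1/K)$.

The remaining conditions on the energies fail on a set of $\mu_0$-measure at most $CNe^{-K^5}$. For the empirical averages this follows from Hoeffding's inequality after truncation, since $Nr^2\ge M^{1/4}/K$. By (3.1) and (3.2), the expected number of collisions leading into this set is negligible.

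The disk cannot reach $|Q|=M$ by time $T$, nor come within $\delta_0/4$ of a wall before $t_*$. The hypothesis of Proposition 3.3 is therefore satisfied. It suffices to prove the theorems for the auxiliary process.

### 7.2. The limit process

Put
$$
Z(t)=\frac{MV(t)+\nu\Lambda Q(t)}{\sqrt{\Lambda T_0}},\qquad g=\exp\Big(i\langle\xi,Z\rangle+\frac{\sigma^2|\xi|^2t}{2T_0}\Big).
$$
By (1.3), the transport term in $\mathcal Lg$ cancels the mean force, and the time derivative cancels the variance. What remains satisfies $|\mathcal Lg|\lesssim r/T_0$.

After the exit time, continue $Z$ by the increments of an independent copy of $\sigma\mathbf W(t/T_0)$. By (7.1), for each fixed $\xi$,
$$
\mathbb E\big[e^{i\langle\xi,Z(t_l)-Z(t_k)\rangle}\mid\text{history before }t_k\big]=e^{-\sigma^2|\xi|^2(t_l-t_k)/(2T_0)}+o(1),
$$
uniformly in $k,l$, outside a negligible event.

This identifies the finite-dimensional limits. It also verifies Aldous's tightness criterion [A] for $Z$ sampled at the times $t_k$. By (C), the oscillation of $Z$ within each window tends to zero, uniformly in probability. Thus $Z(\tau T_0)-Z(0)$ converges weakly to $\sigma\mathbf W(\tau)$. We may couple the two so that the convergence is uniform in probability.

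### 7.3. Proofs of Theorems 1–3

If $\varepsilon=0$, then up to the stopping time
$$
\mathcal V(\tau)-\mathbf v_0+\nu\,(\mathcal Q(\tau)-Q_0)=\sigma\mathbf W(\tau)+o(1),\qquad \frac{d\mathcal Q}{d\tau}=\mathcal V.
$$
The solution of this linear equation depends continuously on its right side. This proves Theorem 1.

If $\varepsilon>0$, then
$$
\frac M{\Lambda T_0}\,\frac{d\mathcal Q}{d\tau}+\nu\,(\mathcal Q(\tau)-Q_0)=\sigma\mathbf W(\tau)+o(1).
$$
The coefficient of the derivative is of order $M^{-2\varepsilon}$. Variation of constants and the uniform continuity of $\mathbf W$ show that $\mathcal Q\to Q_0+(\sigma/\nu)\mathbf W$ uniformly. This proves Theorem 2.

If $\varepsilon<0$, then $\mathcal V-\mathbf v_0+\nu\Lambda M^{-1/2}(\mathcal Q-Q_0)$ tends to zero uniformly, and $\Lambda M^{-1/2}\to0$. Since $d\mathcal Q/d\tau=\mathcal V$, Theorem 3 follows. ∎

## 8. Open problems

**Slow particles.** A particle of speed $s$ needs a time of order $1/s$ to return. Section 5 compares the deviation of the disk over such a time with its spreading over a time of order one. This comparison fails when $s$ is a fixed negative power of $M$. A local limit estimate on longer time scales might remove the lower bound on speeds and admit the Maxwellian.

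**Collisions with the walls.** One expects specular reflection in Theorem 1 and normal reflection in Theorem 2. Near a wall, returns are no longer rare, and we lose the factor $\sqrt r$ in Proposition 3.5.

**A disk of fixed size.** For $\alpha=0$, recollisions should change the friction and make it depend on $Q$, through the Green–Kubo matrix of [CD]. Our resampling does not apply, because hardly any particle avoids the disk for a whole window.

## Appendix A. Growth of wave fronts

Use the standard coordinates $(\mathsf r,\phi)$ for the collision map of $\mathcal D$, and let $\mathcal K$ be the curvature of the boundary. An *unstable curve* is a $C^1$ curve of bounded length with slope $d\phi/d\mathsf r=\mathcal K+\mathcal B\cos\phi$, where $0\le\mathcal B\le C$.

We cut its images at singularities and at the boundaries of the usual homogeneity strips. The *weight* of a component is the supremum on it of the inverse of the expansion factor.

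We use the one-step expansion estimate [CM, Lemma 5.56], also proved in [CD, Section 4.4]. In an adapted metric, equivalent to the Euclidean one, the components of the image of a sufficiently short unstable curve have total weight at most $\vartheta<1$. The proof uses only the cone condition on tangent vectors.

The next lemma is standard for curves of bounded curvature [DZ]. We need it for $C^1$ curves.

**Lemma A.1.** *The components of the $n$-th image of an unstable curve $\Gamma$ have total weight at most $C(\vartheta^n+\operatorname{length}\Gamma)$.*

*Proof.* We first check that distortion is bounded. If $\ell_j$ is the $j$-th free path, then
$$
\Big|\frac{d\mathsf r_{j+1}}{d\mathsf r_j}\Big|=\frac{\cos\phi_j+\ell_j(2\mathcal K_j+\mathcal B_j\cos\phi_j)}{\cos\phi_{j+1}},\qquad
\frac1{\mathcal B_{j+1}}=\ell_j+\frac{\cos\phi_j}{2\mathcal K_j+\mathcal B_j\cos\phi_j}.
$$
The numerator in the first formula is Lipschitz in its arguments and bounded away from zero. The second formula is Lipschitz in $\ell_j,\mathcal K_j,\phi_j$ and is a uniform contraction in $\mathcal B_j$.

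Consider two points of one component of the $n$-th image. At time $j$ they are exponentially close in $n-j$. For $j\ge1$ the same holds for their values of $\log\cos\phi_j$, by homogeneity. The differences between their values of $\mathcal B_j$ therefore have bounded sum. So their expansion factors have bounded ratio.

At each iteration, subdivide long components into pieces short enough for the one-step estimate, with lengths bounded below. Components with no long ancestor have total weight at most $C\vartheta^n$.

By bounded distortion, the long pieces at time $j$ have total weight at most $C\operatorname{length}\Gamma$. The components whose last long ancestor occurs at time $j$ thus have weight at most $C\vartheta^{n-j}\operatorname{length}\Gamma$. Sum over $j$. ∎

Fix a ball $\mathbb B$ of radius $2r$ whose center is at distance at least $\delta_0/4$ from the walls. Describe a straight trajectory crossing $\mathbb B$ by its direction $\theta$, its signed distance $b$ from the center, its speed $s$, and the time $t$ of closest approach. Speeds are taken in $[s_-/2,2s_+]$.

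A connected $C^1$ family of such trajectories is a *beam* if
$$
|d\theta|+|ds|+|dt|\le C_2|db|.
$$
It is a *fan* if $\theta$ ranges over a bounded interval and
$$
|db|+|ds|+|dt|\le C_3\,r\,|d\theta|.
$$
The constant $C_2$ is chosen first.

**Lemma A.2.** *(a) Follow a fan along free orbits for a length $\lesssim1$. Its further crossings of $\mathbb B$ are covered by countably many beams with $\sum\sup|d\theta/db'|\lesssim1$. Here $\theta$ parametrizes the fan and $b'$ parametrizes the beam.*

*(b) Let a disk move uniformly inside $\mathbb B$ with speed at most $\bar v$. The trajectories of a beam that hit it form one fan after the collision (1.1). Its direction $\theta'$ satisfies $|db|\le Cr|d\theta'|$.*

*Proof.* (a) At the first reflection, the fan gives boundedly many unstable curves. Apply Lemma A.1 for each of the $\lesssim1$ possible numbers of reflections. By finite horizon, a flight can meet only boundedly many lifts of $\mathbb B$.

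The last flight has length bounded below. So $|db'|$ dominates both $|d\theta'|$ and arclength on the last unstable curve, with constants independent of $C_3$. Flights that reach another lift without reflection are treated directly in the same way. This gives the bound on the sum, and also $|db'|\ge c|d\theta|$.

The speed is unchanged. By the first variation formula, the path length between the two closest approaches has differential $O(r)(|d\theta|+|d\theta'|)$. Hence $|ds'|+|dt'|\lesssim r|db'|$, and the new families are beams.

(b) In the frame of the disk, the impact parameter has differential $(1+o(1))\,db$. So the colliding trajectories form an interval.

Let $\omega$ be the angle of $\mathbf n$ and $t_c$ the collision time. Differentiating the contact condition $q(t_c)=Q(t_c)+r\mathbf n$ gives $|db|+|dt_c|\le Cr|d\omega|$.

By (1.1), up to errors $O(\bar v)$ in $C^1$, we have $\theta'=2\omega+\pi-\theta$ and $s'=s$. So $d\theta'=(2+o(1))\,d\omega$ and $|ds'|\le Cr|d\omega|$. The contact point lies in $\mathbb B$ and has differential $O(r)\,d\omega$. Therefore $|db'|+|dt'|\le Cr|d\omega|$. ∎

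**Corollary A.3.** *Fix an incoming trajectory and $n$ uniform motions of the disk as above. Translate the first motion by a variable amount transverse to the trajectory. The translations for which the particle can hit these $n$ disks in turn, with flights of length $\lesssim1$, have measure at most $(K^Cr)^n$.*

*Proof.* Relative to the first disk, the incoming trajectories form a parallel beam. The computation in Lemma A.2(b) shows that the outgoing ones form a fan, with inverse expansion at most $Cr$. By Lemma A.2, each further flight and collision multiplies the sum of the inverse expansions of the fans by $\lesssim r$. Each fan has bounded angular width. ∎

*Proof of Lemma 3.2.* The rays from one point form a fan, and each beam has width at most $4r$. So (a) follows from Lemma A.2(a).

The flux out of $\mathbb B_Q$ is $O(r)$. By (a), its returning part is $\lesssim r^2$. Multiplying by the available time and adding the volume of the ball gives (b).

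For (c), start with an unstable curve. Consider the parts of its first $CL$ images whose next flight meets $\mathbb B_Q$. They are curves of length $O(r)$ and total weight $\lesssim1$. After $K$ more reflections, Lemma A.1 multiplies their total weight by at most $C(\vartheta^K+r)$. Each such stage therefore multiplies the weight by $\lesssim r$.

An orbit that meets the ball in $3K^5$ consecutive windows completes at least $K^5$ stages. Foliate the collision space by unstable curves and integrate. The resulting bound is $C(K^Cr)^{K^5}\le e^{-2K^5}$. ∎
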